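# The isochore versal deformation theorem in the $C^\infty$ category

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth function germ of finite Milnor number $\mu$ has a $\mu$-parameter deformation that is versal for $C^\infty$ volume-preserving changes of coordinates. The analytic case is due to Colin de Verdière and Garay. We deduce smooth canonical normal forms for all versal corank-one singular points of integrable systems. For parabolic points this answers a question of Kudryavtseva and Martynchuk. The main step is a Malgrange-type division theorem for the operator $v\mapsto\operatorname{div}(Gv)$.

## 1. Results

Throughout, $x\in\mathbb R^n$ with $n\ge2$, $s\in\mathbb R^m$ is a parameter, and smooth means $C^\infty$. Unless stated otherwise, vector fields, $\operatorname{div}$ and $d$ act in $x$ only. The rings of smooth germs at $0$ are $\mathcal E_x$, $\mathcal E_s$ and $\mathcal E_{x,s}$.

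Let $f\in\mathcal E_x$, $f(0)=0$, have a critical point at $0$ of finite Milnor number $\mu=\dim\mathcal E_x/(\partial f)$. A *deformation* of $f$ is a germ $F\in\mathcal E_{x,s}$ with $F(\cdot,0)=f$. A deformation $F'(x,s')$ is *induced* from $F$ if
$$F'(x,s')=E(x,s')\,F(\Phi_{s'}(x),a(s')),$$
where all data are smooth, each $\Phi_{s'}$ preserves $dx=dx_1\wedge\dots\wedge dx_n$, and $\Phi_0=\mathrm{id}$, $E(\cdot,0)=1$, $a(0)=0$. We call $F$ *isochore versal* if every deformation of $f$ is induced from it. Put
$$TF=\{v(F)+eF:\ \operatorname{div}v=0,\ e\in\mathcal E_{x,s}\},\qquad N_f=\mathcal E_x/Tf .$$

**Theorem 1 (versality).** *We have $\dim N_f=\mu$. A deformation $F$ is isochore versal if and only if the germs $\partial_{s_i}F(\cdot,0)$ span $N_f$.*

If $f$ is quasi-homogeneous, then $Tf\subset(\partial f)$, so $N_f$ is the usual local algebra.

**Theorem 2 (volume forms).** *Let $F$ be any deformation of $f$, let $\phi_1,\dots,\phi_\mu\in\mathcal E_x$ be a basis of $N_f$, and let $\omega_s$ be a smooth family of volume forms. There are smooth germs $c_i$ and a smooth family of local diffeomorphisms $\Psi_s$ preserving $F(\cdot,s)$, with $\Psi_0(0)=0$, such that*
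$$\Psi_s^*\omega_s=\sum_i c_i(F,s)\,\phi_i\,dx .$$

Next, let $H=(H_1,\dots,H_k)$ be smooth Poisson-commuting functions on a symplectic $2k$-manifold. Consider a point where $H=0$ and $\operatorname{rank}dH=k-1$. After a linear change of $H$, the Darboux–Carathéodory theorem gives coordinates with
$$\omega=dx\wedge dy+\sum_{j<k}d\lambda_j\wedge d\varphi_j,\qquad H=(\lambda,F(x,y,\lambda)),$$
where $f=F(\cdot,\cdot,0)$ is critical at $0$. Call the point *versal* if $\mu<\infty$ and the germs $1$ and $\partial_{\lambda_j}F|_{\lambda=0}$ span $N_f$. A *parabolic point* is a versal point with $k=2$ and $f$ of type $A_2$.

**Theorem 3 (integrable systems).** *Let $\phi_1,\dots,\phi_{\mu-1},1$ be a basis of $N_f$. Near a versal point there are smooth canonical coordinates and a local diffeomorphism $a$ of $\mathbb R^k$ such that*
$$a\circ H=\Big(\lambda_1,\dots,\lambda_{k-1},\ f(x,y)+\sum_{i<\mu}\lambda_i\phi_i(x,y)\Big).$$
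*If an orientation-preserving diffeomorphism takes $f$ to a quasi-homogeneous $f_0$, then $f$ may be replaced by $f_0$ in this statement. In particular, every parabolic point has the smooth normal form*
$$(\lambda,\ x^2-y^3+\lambda y),\qquad \omega=dx\wedge dy+d\lambda\wedge d\varphi .$$

All three theorems rest on the following one.

**Theorem 4 (division).** *Let $\delta\ge2$ be even and let*
$$G=x_1^\delta+\dots+x_n^\delta+\sum_{|\alpha|<\delta}a_\alpha(s)x^\alpha,\qquad a_\alpha\in C^\infty(\mathbb R^m).$$
*Every $g\in C^\infty(\mathbb R^n\times\mathbb R^m)$ can be written, with smooth $c_\alpha$ and $v$, as*
$$g=\sum_{0\le\alpha_i\le\delta-2}c_\alpha(s)x^\alpha+\operatorname{div}(Gv).$$

### Previous results and what is new

*Analytic category.* Colin de Verdière [CdV], motivated by semiclassical analysis, proved Theorem 1 for quasi-homogeneous plane curves and posed the general problem. Garay [G1, G2] solved it. Theorem 2 without parameters is due to Françoise [F]. The analytic parabolic normal form follows from [VG] and [G1]. These proofs use complex-analytic finiteness theorems, which do not apply to smooth functions.

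*Smooth category.* Colin de Verdière and Vey [CV] treated Morse points. Roche [R] studied the relative cohomology of a single germ of finite codimension. Martynchuk and Vũ Ngọc [MV] classified single $A_k$ Hamiltonians in the plane. Kudryavtseva and Martynchuk [KM] showed that actions classify parabolic orbits. They left open whether a parabolic point has the smooth canonical normal form above [KM, Remark 1.7], which is the first degenerate case of Theorem 3.

The new results are the smooth statements in families, for every singularity of finite Milnor number, every $n\ge2$ and any number of parameters. I do not claim Theorem 2 without parameters as new. The smooth coefficients $c_i$ are generally not unique, and I do not describe the relations among them.

### Method

We use the scheme of [MV], which goes back to [CV]. Moser's method gives a cohomological equation. One solves it up to a flat error and chooses the normal form so that the periods of the error vanish.

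In [MV] these steps use an explicit monomial recursion and Abel inversion. Here they use the Bernstein–Sato equation and a Łojasiewicz inequality for period matrices. A Noetherian induction handles the changes of topology as $s$ varies.

## 2. Quoted results

**(T1) Polynomial division** [Ma]. Let $Q(t,y)$ be a monic polynomial in $t$ with coefficients in $C^\infty(\mathbb R^l)$. Every smooth $g(t,y)$ equals $Qe+r$, with $e,r$ smooth and $r$ a polynomial in $t$ of degree less than $\deg Q$.

**(T2) Bernstein–Sato equation** [Be, K]. For nonconstant $G\in\mathbb C[x]$ there are $P\in\mathbb C[\sigma,x]\langle\partial_x\rangle$ and a nonzero $b\in\mathbb Q[\sigma]$, all of whose roots are negative, with $P(\sigma)G^{\sigma+1}=b(\sigma)G^\sigma$.

**(T3) Nash triviality** [CS]. Given a semialgebraic family of Nash submanifolds of $\mathbb R^n$, the base has a finite partition into Nash manifolds over each of which the family is Nash trivial.

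**(T4) Schwartz de Rham theorem** [AG]. Let $Y$ and $\Sigma$ be affine Nash manifolds, with $Y$ connected, oriented and of dimension $n$. A Schwartz relative $n$-form on $Y\times\Sigma\to\Sigma$ with zero fibre integrals is the relative differential of a Schwartz relative $(n-1)$-form.

**(T5) Volumes** [CLR]. If the fibres of a globally subanalytic family have finite volume, that volume is a polynomial in finitely many globally subanalytic functions and logarithms of positive such functions.

Below, "subanalytic" means globally subanalytic. We also use the following standard facts [DM].

- Subanalytic sets are closed under first-order definitions and have finitely many components.
- A subanalytic function on a Nash manifold is analytic on a dense open subanalytic set.
- A positive subanalytic function of $t>0$ is at least $t^M$ near $0$, for some $M$.

**(T6) Brieskorn module** [Br, S]. For analytic $f$ of Milnor number $\mu$, the space $\Omega^n/(f\Omega^n+df\wedge d\Omega^{n-2})$ has dimension $\mu$, both for convergent and for formal forms.

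**Borel's lemma.** For a sequence $u_j$ in a Fréchet space $V$ there is a smooth $U:\mathbb R\to V$ such that, for every $N$, we have $U(z)=\sum_{j<N}z^ju_j+z^NU_N(z)$ with $U_N$ smooth.

## 3. Reduction of Theorem 4 to a generic stratum

We may treat the $a_\alpha$ as additional independent parameters and substitute $a_\alpha(s)$ at the end. So assume $G\in R[x]$, where $R=\mathbb R[s]$.

Call $x^\alpha$ *reduced* if all $\alpha_i\le\delta-2$. Let $\mathcal P$ be the $C^\infty(\mathbb R^m)$-span of the reduced monomials, and put
$$\mathcal C=C^\infty(\mathbb R^n\times\mathbb R^m),\qquad \mathcal N=\mathcal P+\operatorname{div}(G\,\mathcal C^n).$$
We must show that the $C^\infty(\mathbb R^m)$-module $\mathcal N$ equals $\mathcal C$.

**Lemma 5.**

(a) *For any commutative $R$-algebra $A$, the reduced monomials generate $A[x]/\operatorname{div}(GA[x]^n)$ over $A$. In particular $C^\infty(\mathbb R^m)[x]\subset\mathcal N$.*

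(b) *$\mathcal C=\mathcal P+\sum_i\mathcal C\,\partial_iG$.*

(c) *$\mathcal C=\mathcal N+G^k\mathcal C$ for every $k\geq0$.*

*Proof.* (a) Suppose $\alpha_i\ge\delta-1$. Put
$$v=\delta^{-1}x^\alpha x_i^{1-\delta}\partial_i,\qquad u=v-\frac{\operatorname{div}v}{|\alpha|+n}\sum_jx_j\partial_j .$$
Euler's identity gives $\operatorname{div}\big((\sum_j x_j^\delta)u\big)=x^\alpha$. So $x^\alpha-\operatorname{div}(Gu)$ has lower degree than $x^\alpha$, and we conclude by induction.

(b) We have $\partial_iG=\delta x_i^{\delta-1}+{}$terms of lower degree. So the reduced monomials generate $R[x]/(\partial G)$ over $R$. Hence the ideal $(\partial G)$ contains a monic $Q_i\in R[x_i]$ for each $i$. Divide successively by $Q_1,\dots,Q_n$ using (T1), and reduce the polynomial remainder modulo $(\partial G)$.

(c) Write $g=r+v(G)$ by (b). Then
$$G^kg=G^kr+\tfrac1{k+1}\operatorname{div}(G^{k+1}v)-\tfrac1{k+1}G^{k+1}\operatorname{div}v .$$
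Now use (a) and induction on $k$. ∎

### The stratum of a prime ideal

Let $I\subset R$ be a prime ideal of height $h$. We choose $q_1,\dots,q_h\in I$ and $p\in R\setminus I$, and put
$$A=(R/I)[1/p],\qquad \Sigma=\{s\in\mathbb R^m:\ q(s)=0,\ p(s)\ne0\}.$$
After renumbering the $s_j$, the choice can be made so that the following hold.

- **(P1)** The $q_i$ generate $IR[1/p]$, and $\det(\partial q_i/\partial s_j)_{i,j\le h}$ divides $p$.
- **(P2)** There are $\nu\ge1$, an operator $P\in A[\sigma,x]\langle\partial_x\rangle$ of order at most $\nu$, and $b\in\mathbb Q[\sigma]$, such that $P(k)G^{k+1}=b(k)G^k$ in $A[x]$ and $b(k)\ne0$ for all integers $k\ge0$.
- **(P3)** The family $\{x:G(x,s)\ne0\}$ is Nash trivial over each component of $\Sigma$.

Each property persists when $p$ is multiplied by an element outside $I$, so we can arrange them in turn.

Property (P1) is generic smoothness. It makes $\Sigma$ empty or a Nash manifold of dimension $m-h$.

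For (P2), embed $K=\operatorname{Frac}(R/I)$ in $\mathbb C$ as an abstract field and use (T2). Apply a $K$-linear retraction $\mathbb C\to K$ to the coefficients of $P$, and absorb the denominators into $p$.

For (P3), apply (T3). The Zariski closure of the pieces of dimension less than $m-h$ also has dimension less than $m-h$. So it lies in the zero set of a polynomial outside $I$. The other pieces are open in $\Sigma$.

On $\{p\neq0\}$, the functions $(q_1,\dots,q_h,s_{h+1},\dots,s_m)$ are local coordinates. Let $\eta_1,\dots,\eta_h,\theta_{h+1},\dots,\theta_m$ be their coordinate vector fields. These have coefficients in $p^{-1}R$. The $\theta_a$ act on $A$ and form a frame of $\Sigma$.

A smooth function on $\mathbb R^n\times\Sigma$ is

- *tempered* if, on each bounded set, each derivative $\partial_x^\alpha\theta^\beta$ is $O(|p|^{-M})$ for some $M$;
- *rapid* if, on each bounded set, each such derivative is $O(|p|^M)$ for all $M$.

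Here "bounded" refers to $\mathbb R^{n+m}$. Let $\mathcal S$ be the Fréchet space of rapid functions, and let $\mathcal S_0$ consist of those independent of $x$.

We use the same terms on $\mathbb R^n\times\{p\ne0\}$, with all partial derivatives. There, rapid functions extend by zero to a subspace $\mathcal C_p\subset\mathcal C$, which contains $\bigcap_Mp^M\mathcal C$.

**Lemma 6.** *Restriction $\mathcal C_p\to\mathcal S$ is onto, and its kernel lies in $I\mathcal C$. Elements of $\mathcal S_0$ have extensions independent of $x$.*

*Proof.* By a partition of unity in $s$, it suffices to work over a ball $B$. For small $\epsilon>0$ consider the tube
$$\mathcal T=\{s\in B:\ |q(s)|<\epsilon\,p(s)^2\}.$$
For $s\in\mathcal T$, let $\gamma_t(s)$ be the integral curve from $s$ of $-\sum_iq_i(s)\eta_i$, with the coefficients $q_i(s)$ frozen. As long as $|p(\gamma_t)|\ge|p(s)|/2$, its speed is $O(\epsilon|p(s)|)$. So it exists for $0\le t\le1$, with $|p(s)|/2\le|p(\gamma_t)|\le2|p(s)|$.

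Along this curve $q=(1-t)q(s)$, and $s_{h+1},\dots,s_m$ are constant. Hence $\gamma_1$ maps $\mathcal T$ to $\Sigma$ and fixes $\mathcal T\cap\Sigma$. Implicit differentiation shows that the derivatives of $\gamma_t$ are bounded by powers of $1/|p|$, uniformly in $t$.

Let $\chi=\chi_0(|q|^2/(\epsilon^2p^4))$, where $\chi_0\in C_c^\infty(-1,1)$ equals $1$ near $0$. This function is tempered. For $u\in\mathcal S$, the function $\chi\cdot(u\circ\gamma_1)$ is a rapid extension.

If $g\in\mathcal C_p$ vanishes on $\mathbb R^n\times\Sigma$, then
$$g=\sum_iq_i\Big(\chi\int_0^1(\eta_ig)\circ\gamma_t\,dt+(1-\chi)\frac{q_i\,g}{|q|^2}\Big),$$
and the expressions in parentheses are rapid. This also covers $\Sigma=\emptyset$, since then $\mathcal T=\emptyset$. ∎

**Proposition 7.** $G^\nu\mathcal S\subset\mathcal S_0[x]+\operatorname{div}(G\mathcal S^n)$.

This is proved in Section 4.

*Proof of Theorem 4.* Call an ideal $I\subset R$ *good* if $\mathcal C=\mathcal N+I\mathcal C$. The ideal $R$ is good. Products of good ideals are good, and so is any ideal containing a good one.

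Suppose the zero ideal is not good, and let $I$ be maximal among the ideals that are not good. Then $I$ is prime: if $ab\in I$ with $a,b\notin I$, then $I$ contains the good ideal $(I+(a))(I+(b))$.

Choose $p$ and $\nu$ as above. The ideal $I+(p)$ is good, so Lemma 5(c) gives
$$\mathcal C=\mathcal N+I\mathcal C+pG^\nu\mathcal C .$$
Let $\iota_1,\dots,\iota_l$ generate $I$. On $\mathcal P\times\mathcal C^n\times\mathcal C^l$ define
$$L(r,v,w)=r+\operatorname{div}(Gv)+\sum_i\iota_iw_i .$$
Given $g_0\in\mathcal C$, choose recursively $u_j$ and $g_{j+1}$ with
$$Lu_j=G^\nu(g_j-pg_{j+1}).$$

Apply Borel's lemma to the pairs $(u_j,\,g_j-pg_{j+1})$ in the Fréchet space $\{(u,e):Lu=G^\nu e\}$, and substitute $z=p(s)$. This substitution commutes with $L$, because $L$ does not differentiate in $s$. We obtain $Lu=G^\nu e$, where for every $N$
$$e\equiv\sum_{j<N}p^j(g_j-pg_{j+1})\equiv g_0\pmod{p^N\mathcal C}.$$
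Thus $g_0-e\in\mathcal C_p$. By Proposition 7, Lemma 6 and Lemma 5(a), we have $G^\nu(g_0-e)\in\mathcal N+I\mathcal C$.

Hence $G^\nu\mathcal C\subset\mathcal N+I\mathcal C$. By Lemma 5(c), $I$ is good, a contradiction. ∎

## 4. Proof of Proposition 7

The finitely many components of $\Sigma$ can be treated separately, so let $\Sigma$ now denote one of them. It is closed in $\{p\ne0\}$. Write $g\sim g'$ if $g-g'\in\operatorname{div}(G\mathcal S^n)$.

### Step 1. Making the error flat

Integration by parts gives $g\,Pu=u\,P^tg+\operatorname{div}\beta$, where each term of $\beta$ contains a derivative of $u$ of order less than $\nu$. Take $P=P(\nu+j)$ and $u=G^{\nu+j+1}$. By (P2), for $j\ge0$,
$$G^{\nu+j}g=G^{\nu+j+1}g'+\operatorname{div}(G^{j+1}v).\tag{1}$$
If $g$ lies in $\mathcal S$, or in $A[x]$, then so do $g'$ and the components of $v$.

For $g\in\mathcal S$, iterating (1) produces fields $v_0,v_1,\dots$. Apply Borel's lemma in $\mathcal S^n$ and substitute $z=G$. The function $G$ is bounded on bounded sets and tempered. So we get $v\in\mathcal S^n$ with $v-\sum_{j<N}G^jv_j\in G^N\mathcal S^n$ for all $N$. Therefore
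$$G^\nu g-\operatorname{div}(Gv)\in\mathcal S^\flat:=\bigcap_NG^N\mathcal S .$$
Thus every element of $G^\nu\mathcal S$ is equivalent to an element of $\mathcal S^\flat$. On bounded sets, all derivatives of elements of $\mathcal S^\flat$ are $O(|pG|^M)$ for every $M$.

### Step 2. The period matrix

Let $D_0,\dots,D_r$ be the components of $\{G\ne0\}\subset\mathbb R^n\times\Sigma$. By (P3), each is a Nash product over $\Sigma$ with nonempty connected fibres $D_j(s)$.

We have $G>0$ for large $|x|$, and $n\ge2$. So exactly one component, say $D_0$, has unbounded fibres. The fibres of the others are uniformly bounded for bounded $s$. For $1\le j\le r$ put
$$\Pi_j(g)(s)=\int_{D_j(s)}g\,dx .$$
(If $r=0$, the rest of this step and Step 3 are not needed.)

Since $G$ vanishes on $\partial D_j(s)$, we have $\Pi_j(\operatorname{div}(Gv))=0$. If $G^2$ divides $g$, then $1_{D_j}g$ is $C^1$, so $\theta_a\Pi_j(g)=\Pi_j(\theta_ag)$.

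Let $\mathcal M$ be the image of $G^\nu A[x]$ in $A[x]/\operatorname{div}(GA[x]^n)$. It is finitely generated, by Lemma 5(a) and because $A$ is Noetherian. By (1), it has generators $e_1,\dots,e_N\in G^{\nu+1}A[x]$. Then $\theta_ae_i\in G^\nu A[x]$. Hence the $r\times N$ matrix $\Pi=(\Pi_j(e_i))$ satisfies
$$\theta_a\Pi=\Pi\,\Gamma_a\tag{2}$$
for some matrices $\Gamma_a$ over $A$. On bounded sets, the entries of $\Pi$ are bounded by powers of $1/|p|$. By (2), $\Pi$ is smooth and tempered.

The matrix $\Pi(s)$ has rank $r$ for every $s$. Indeed, suppose $\sum_jc_j\Pi_j(e_i)(s)=0$ for all $i$. Then the compactly supported continuous function $G^\nu\sum_jc_j1_{D_j(s)}$ is orthogonal to every polynomial. So it vanishes, and $c=0$.

### Step 3. A Łojasiewicz inequality

**Lemma 8.** *On each bounded subset of $\Sigma$ we have $\det(\Pi\Pi^T)\ge c|p|^M$ for some $c>0$ and some $M$.*

*Proof.* Let $w$ be the vector of $r\times r$ minors of $\Pi$. Then $|w|^2=\det(\Pi\Pi^T)>0$. By (2),
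$$\theta_aw=B_aw\tag{3}$$
for some matrices $B_a$ over $A$.

Each entry of $\Pi$ is a difference of volumes of two semialgebraic families in $\mathbb R^{n+1}$. By (T5), $w$ is a polynomial in subanalytic functions and their logarithms. These functions are analytic on a dense open subanalytic set $\Sigma'\subset\Sigma$.

Fix a component $U$ of $\Sigma'$. Let $\mathcal O$ be the domain of analytic subanalytic functions on $U$, and let $\mathcal K$ be its fraction field. Write
$$w(s)=W(s,\ell(s)),\qquad \ell_i=\log b_i,\quad 0<b_i\in\mathcal O,$$
where $W$ is a vector of polynomials in $\mathcal O[L_1,\dots,L_k]$. Choose such a representation with $k$ minimal. The derivations
$$\Theta_a=\theta_a+\sum_i(\theta_ab_i/b_i)\,\partial_{L_i}$$
of $\mathcal K[L]$ commute with the $\partial_{L_i}$ and satisfy $\theta_a(Q(\ell))=(\Theta_aQ)(\ell)$.

*(i) The $\ell_i$ are algebraically independent over $\mathcal K$.* This is the classical Ostrowski–Kolchin argument. Suppose there is a nonzero relation $Q(\ell)=0$. Take one with least leading monomial in a graded order, and with leading coefficient $1$.

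Each $\Theta_aQ$ is a relation involving only smaller monomials, so $\Theta_aQ=0$. In particular, the top homogeneous part of $Q$ has constant coefficients. Some $L$-derivative of $Q$ therefore equals $\sum c_iL_i+u$, with $0\ne c\in\mathbb R^k$ and $u\in\mathcal K$.

This derivative is killed by all $\Theta_a$, so $\sum c_i\ell_i+u$ is constant. The analytic function $\sum c_i\ell_i$ is then subanalytic, and so lies in $\mathcal O$. We can thus eliminate one $\ell_i$, which contradicts minimality.

*(ii) $|w|$ has a positive subanalytic lower bound on $U$.* By (i) and (3), we have $\Theta_aW=B_aW$. Let $V$ be the real span of $W$ and all its $L$-derivatives. It is finite-dimensional and stable under the translations $\tau_c:L\mapsto L+c$ for $c\in\mathbb R^k$. For each $Z\in V$, the function $Z(s,\ell(s))$ solves (3).

Suppose $Z(s_0,0)=0$ for some $s_0\in U$. Then the solution given by $\tau_{-\ell(s_0)}Z$ vanishes at $s_0$, hence on all of $U$. By (i), $Z=0$. So, for a Euclidean norm on $V$, the subanalytic function
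$$m_0(s)=\min_{Z\in V,\ \|Z\|=1}|Z(s,0)|$$
is positive on $U$. Moreover,
$$|w(s)|=|(\tau_{\ell(s)}W)(s,0)|\ \ge\ \frac{m_0(s)\,\|W\|}{\|\tau_{-\ell(s)}\|}.$$
The operator $\tau_c$ is polynomial in $c$, and $|\ell_i|\le b_i+1/b_i$. This proves (ii).

Taking all components $U$ together, we get a subanalytic function $m_1$ on $\Sigma'$ with $0<m_1\le\min(1,|w|)$.

*(iii) Passing from $\Sigma'$ to $\Sigma$.* Fix $\rho$. For suitable $\epsilon>0$ and $M\ge2$ we claim that
$$|w(s')|\le2|w(s)|\quad\text{if } s,s'\in\Sigma,\ |s|\le\rho,\ |s'-s|<\epsilon|p(s)|^M .\tag{4}$$
The segment from $s$ to $s'$ lies in a tube as in Lemma 6. Its image under $\gamma_1$ is a path from $s$ to $s'$ in $\Sigma$ on which $|p|\ge|p(s)|/4$. Along this path $\dot w=\sum_{a>h}(s'_a-s_a)B_aw$. The $B_a$ are bounded by a power of $1/|p|$, so Gronwall's inequality gives (4).

For $s\in\Sigma$ with $|s|\le\rho$ put
$$m_2(s)=\sup\{m_1(s'):\ s'\in\Sigma',\ |s'-s|<\epsilon|p(s)|^M\}.$$
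This function is subanalytic, positive and lower semicontinuous, and $m_2\le2|w|$ by (4).

For $t>0$ the set $\{s\in\Sigma:|s|\le\rho,\ |p(s)|\ge t\}$ is compact. The infimum of $m_2$ on it is therefore a positive, nondecreasing, subanalytic function of $t$. Near $0$ it is at least a power of $t$, which proves the lemma. ∎

### Step 4. Solving the equation

Let $g\in G^\nu\mathcal S$. By Step 1, $g\sim g_1$ for some $g_1\in\mathcal S^\flat$. Then $1_{D_j}g_1\in\mathcal S$, so $\Pi_j(g)=\Pi_j(g_1)\in\mathcal S_0$.

By Lemma 8, the right inverse $\Pi^T(\Pi\Pi^T)^{-1}$ of $\Pi$ is tempered. So there are $c_i\in\mathcal S_0$ such that $g-\sum c_ie_i\in G^\nu\mathcal S$ has zero periods. By Step 1 again,
$$g-\sum c_ie_i\sim g_2\in\mathcal S^\flat,\qquad \Pi_1(g_2)=\dots=\Pi_r(g_2)=0 .$$
It remains to show that $g_2\sim0$.

Using a locally finite partition of unity on $\mathbb R^m$, and cutting off the resulting solutions in $s$, we may assume that $g_2$ vanishes for $s$ outside a closed ball $B$. Choose $\rho$ such that $G\ge1$ on $\{|x|\ge\rho\}\times B$.

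Any $u\in\mathcal S$ supported in this set is the divergence of the field $x\int_0^1u(tx,s)t^{n-1}dt$. That field is supported in the same set, so $u\sim0$. Subtracting a suitable such $u$, we may assume that $g_2$ has bounded support and also has zero integral over every $D_0(s)$.

The map $(x,s)\mapsto(x,s,1/(pG))$ embeds each $D_j$ as a closed Nash submanifold, with Nash frame $\partial_{x_i},\theta_a$. So a function on $D_j$ is Schwartz exactly when all its derivatives $\partial_x^\alpha\theta^\beta$ are
$$O\big((1+|x|+|s|+|pG|^{-1})^{-M}\big)\quad\text{for all }M.$$
In particular, $g_2|_{D_j}$ is Schwartz for $0\le j\le r$.

By (P3) and (T4), $g_2=\operatorname{div}\xi_j$ on $D_j$ for a Schwartz field $\xi_j$. The fields $\xi_j/G$ are also Schwartz. Extended by zero across $\{G=0\}$, they define $v\in\mathcal S^n$ with $g_2=\operatorname{div}(Gv)$. This proves Proposition 7, and with it Theorem 4. ∎

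## 5. Proofs of Theorems 1 and 2

**Proposition 9 (isochore preparation).** *We have $\dim N_f=\mu$. Let $F$ be a deformation of $f$, and let $\phi_1,\dots,\phi_k\in\mathcal E_{x,s}$ be such that the $\phi_i(\cdot,0)$ span $N_f$. Then*
$$\mathcal E_{x,s}=\sum_i\mathcal E_s\phi_i+TF .$$

*Proof.* We have $v(F)\,dx=dF\wedge\iota_vdx$, and $\iota_vdx$ is exact precisely when $\operatorname{div}v=0$. Hence, with forms depending smoothly on $s$,
$$\mathcal Q:=\mathcal E_{x,s}/TF\ \cong\ \Omega^n/(F\Omega^n+dF\wedge d\Omega^{n-2}).$$
The right side is invariant under all $s$-dependent changes of $x$, whether or not they preserve volume.

Fix an even $\delta>\mu+1$. By finite determinacy [AGV], $f$ is right equivalent to its Taylor polynomial of degree $\mu+1$ plus $\sum x_i^\delta$. The monomials of degree less than $\delta$ span the local algebra of this polynomial. By the ordinary versality theorem [AGV], we may therefore assume that $F$ is the germ of a function $G$ as in Theorem 4.

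Let $g\in\mathcal E_{x,s}$. Lemma 5(b) also holds for smooth $a_\alpha$, by the substitution at the start of Section 3. Together with Theorem 4, it gives
$$g=r+v(G),\qquad \operatorname{div}v=r_1+\operatorname{div}(Gu),\qquad r,r_1\in\mathcal P .$$
Put $v_1=(\int_0^{x_1}r_1\,dx_1)\,\partial_1$. Then $v_0=v-v_1-Gu$ is divergence free, and
$$g=\big(r+v_1(G)\big)+v_0(G)+u(G)\,G .$$
The first term is a polynomial in $x$ of degree at most $n(\delta-2)+\delta$. The other two lie in $TF$. So $\mathcal Q$ is a finitely generated $\mathcal E_s$-module.

By Hadamard's lemma, $\mathcal Q/\mathfrak m_s\mathcal Q=N_f$, where $\mathfrak m_s$ is the maximal ideal of $\mathcal E_s$. Nakayama's lemma now gives the stated decomposition.

Finally, in these coordinates $f$ is a polynomial, and polynomials span $N_f$. So the convergent quotient in (T6) maps onto $N_f$. By Borel's theorem, $N_f$ maps onto the formal quotient. Both have dimension $\mu$, so $\dim N_f=\mu$. ∎

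*Proof of Theorem 1.* Suppose $F$ is versal and $g\in\mathcal E_x$. Induce $f+\tau g$ from $F$ and differentiate at $\tau=0$. This shows that $g\in Tf+\sum_i\mathbb R\,\partial_{s_i}F(\cdot,0)$.

For the converse we use Martinet's argument, as in [G2]. Given a deformation $F'(x,s')$, put
$$\mathbf F(x,s,s')=F(x,s)+F'(x,s')-f(x),$$
and let $\tau$ be the last coordinate of $s'$. Proposition 9 gives
$$\partial_\tau\mathbf F=\sum_ic_i(s,s')\,\partial_{s_i}\mathbf F+v(\mathbf F)+e\mathbf F,\qquad\operatorname{div}v=0 .$$
The field $Z=\partial_\tau-\sum c_i\partial_{s_i}-v$ satisfies $Z\mathbf F=e\mathbf F$. It projects to the parameter space, and its flow preserves the volume of the fibres. Flowing along $Z$ to $\{\tau=0\}$ shows that $\mathbf F$ is induced from $\mathbf F|_{\tau=0}$.

Repeating this for the remaining coordinates of $s'$, we find that $\mathbf F$ is induced from $F$. Hence so is $F'=\mathbf F|_{s=0}$. ∎

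*Proof of Theorem 2.* Apply Proposition 9 to $F-t$, with parameters $(t,s)$. This gives
$$\omega_s=\sum_ic_i(t,s)\phi_i\,dx+dF\wedge d\eta+(F-t)e\,dx .$$
Substitute $t=F(x,s)$ and put $\tilde\eta=\eta|_{t=F}$. Since $dF\wedge dF=0$, we get
$$\omega_s=\omega'_s+dF\wedge d\tilde\eta,\qquad \omega'_s=\sum_ic_i(F,s)\phi_i\,dx .$$
The form $dF$ vanishes at $(x,s)=0$. So the forms $\omega^\tau=\omega'_s+\tau\,dF\wedge d\tilde\eta$, for $0\le\tau\le1$, are volume forms near that point.

Define $X_\tau$ by $\iota_{X_\tau}\omega^\tau=dF\wedge\tilde\eta$. Then $X_\tau(F)=0$, the field $X_\tau$ vanishes at $(x,s)=0$, and $\mathcal L_{X_\tau}\omega^\tau+\partial_\tau\omega^\tau=0$. Its time-one map is the required $\Psi_s$. ∎

## 6. Proof of Theorem 3

In this section $d$ is the full exterior derivative.

**From a family of curves to an integrable system.** Let $K(x,y,s)$, $s\in\mathbb R^k$, be a germ with $K(0)=0$ and $\partial_sK(0)\ne0$. Give $\mathbb R^2\times T^*\mathbb R^k$ the symplectic form $d(x\,dy-\sum\sigma_j\,ds_j)$. Let $M_K$ be the local symplectic quotient of the hypersurface $\{K=0\}$ by its characteristics. The functions $s_j$ commute with $K$, so they descend to $M_K$.

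For $K=F(x,y,s_1,\dots,s_{k-1})-s_k$, the slice $\sigma_k=0$ is transverse to the characteristics. It identifies $(M_K,s)$ with the system $H=(\lambda,F)$ in canonical coordinates.

**Invariance.** Suppose $K=E\cdot K'(\Phi_s(x,y),a(s))$, where $E$ is a unit, $a$ is a local diffeomorphism fixing $0$, and $\Phi_s=(X,Y)$ preserves area, with $\Phi_0(0)=0$.

The form $X\,dY-x\,dy$ is closed on each plane $s=\text{const}$. So it equals $dS+\sum u_j\,ds_j$ for some smooth $S$ and $u_j$. Define $\sigma'$ by
$$\sum_j\sigma'_j\,da_j=\sum_j\big(\sigma_j+u_j-u_j(0)\big)\,ds_j .$$
The map $(x,y,s,\sigma)\mapsto(X,Y,a,\sigma')$ changes the primitive by a closed form, so it is symplectic. It fixes the origin and maps $\{K=0\}$ to $\{K'=0\}$. It therefore induces a symplectomorphism $M_K\to M_{K'}$ covering $a$.

**The normal form.** At a versal point, $K=F-s_k$ is a deformation of $f$ whose derivatives $\partial_{s_j}K|_{s=0}$ span $N_f$. By Theorem 1,
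$$K=E\cdot\Big(f+\sum_{i<\mu}a_i(s)\phi_i-a_k(s)\Big)\circ\Phi_s .$$
Differentiating at $s=0$ and passing to $N_f$ shows that $(a_1,\dots,a_{\mu-1},a_k)$ is a submersion. Complete it to a local diffeomorphism $a=(a_1,\dots,a_k)$. Invariance now gives the stated normal form.

**The quasi-homogeneous case.** Let $f\circ\psi=f_0$ and $\psi^*(dx\wedge dy)=(1+g)\,dx\wedge dy$, with $1+g>0$. Let $\xi=w_1x\partial_x+w_2y\partial_y$ be the Euler field, so that $\xi f_0=f_0$ and $w_1,w_2>0$. Then $g=\operatorname{div}(u\xi)$, where
$$u=\int_0^1g(t^{w_1}x,t^{w_2}y)\,t^{w_1+w_2-1}\,dt .$$
The Moser field $-u\xi/(1+\tau g)$ vanishes at $0$ and preserves the ideal $(f_0)$. Composing its time-one map with $\psi$ gives an area-preserving $\Phi$ with $f\circ\Phi=Ef_0$ for a unit $E$.

The map $\phi\mapsto E^{-1}(\phi\circ\Phi)$ sends $Tf$ onto $Tf_0$. So $E^{-1}(K\circ\Phi)$ is a deformation of $f_0$ satisfying the spanning condition. By invariance it defines the same system, and the preceding paragraph applies to it.

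At a parabolic point we can take $f_0=x^2-y^3$, after changing the sign of $H_2$ if necessary. The symmetry $x\mapsto-x$ adjusts the orientation, and $y,1$ is a basis of $N_{f_0}$. ∎

**Remark.** It is also asked in [KM, Remark 1.7] whether, in these coordinates, the Taylor series of the periodic action $J$ classifies parabolic *orbits*. The Taylor series at the origin does not.

On $\mathbb R^3\times S^1$ take the system $(\lambda,\,x^2-y^3+\lambda y)$ with the two forms $dx\wedge dy+dJ_i\wedge d\varphi$, where $J_1=\lambda$ and $J_2=\lambda+e^{-1/\lambda^2}$. By [KM, Theorem 1.3], an equivalence would give a base diffeomorphism that preserves the swallow-tail domain and the action of the vanishing cycle, and matches $J_1$ with $J_2$.

That action tends to $0$ on one boundary branch and to $c\lambda^{5/4}$, with $c>0$, on the other. So the second branch would be fixed pointwise. This would force $J_1=J_2$ for small $\lambda>0$, which is false.
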